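\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bN}{\mathbb N}\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fm}{\mathfrak m}
\newcommand{\hvol}{\widehat{\rm vol}}
\DeclareMathOperator{\EH}{EH}\DeclareMathOperator{\Yam}{Yam}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Fut}{Fut}

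\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Stability of Singularities: Beyond the Log Terminal Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li and Xu showed that a finitely generated valuation over a klt singularity minimizes the normalized volume exactly when its cone is K-semistable, and that such a valuation is unique. We extend this to normal singularities that need be neither klt nor $\bQ$-Gorenstein, using an Einstein--Hilbert functional on filtrations. Whenever its infimum is negative, a degeneration is K-semistable if and only if it is a minimizer, and the minimizer is unique, finitely generated or not. We also determine exactly which normal $\bQ$-Gorenstein singularities have a K-semistable degeneration. Without the $\bQ$-Gorenstein condition, uniqueness can fail when the infimum is positive, and existence can fail when it is finite and negative.
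\end{abstract}

\tableofcontents

\section{Introduction}

The ground field is $\bC$. For a klt singularity, Li and Xu \cite[Theorems 1.1 and 1.3]{LX18} proved that a quasi-monomial valuation with finitely generated graded ring minimizes the normalized volume $\hvol$ of \cite{Li18} if and only if the associated cone is K-semistable, and that it is then the only quasi-monomial minimizer up to scaling. It is now known that a minimizer exists \cite{Blu18}, is quasi-monomial \cite{Xu20}, is unique \cite{XZ21,BLQ24} and is finitely generated \cite{XZ25}. This stable degeneration theorem has been extended to families \cite{Che24} and to log Fano fibration germs \cite{HMQWZ26}; see \cite{XZ26} for a survey.

All these results concern klt pairs. K-semistability, however, makes sense for every polarized affine cone \cite{CS18}. In this paper we study K-semistable degenerations of an arbitrary normal singularity.

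\subsection{The functional and the strategy}

By a \emph{singularity} $x\in(X,D)$ we mean a closed point on a normal affine variety of dimension $n\ge2$, with a $\bQ$-divisor $D$ whose coefficients lie in $[0,1]$. We do not assume that $K_X+D$ is $\bQ$-Cartier. Let $(R,\fm)$ be the local ring. Given an $\fm$-primary ideal $\fa$, take a log resolution $Y$, write $\fa\cO_Y=\cO_Y(L)$, and let $B_Y$ be the strict transform of $D$ plus the reduced exceptional divisor. Put
\[
e(\fa)=-L^n,\qquad \sigma(\fa)=(K_Y+B_Y)\cdot L^{n-1}.
\]
Both numbers extend to filtrations $F$ of $R$ (Section \ref{s-pre}). We define
\[
\EH(F)=\frac{\sigma(F)}{e(F)^{1-1/n}},\qquad \Yam=\Yam(x,X,D)=\inf_F\EH(F)\in[-\infty,\infty).
\]
If $K_X+D$ is $\bQ$-Cartier and $v$ is a quasi-monomial valuation, then $\EH(v)=A_{X,D}(v)\,{\rm vol}(v)^{1/n}$ (Lemma \ref{l-val}). Thus $\EH$ extends $\hvol^{1/n}$. On the Reeb vectors of a cone it is, up to normalization, the Einstein--Hilbert functional of Sasaki geometry \cite{MSY08,BHLT17}. Its infimum is an algebraic analogue of the CR Yamabe invariant, whose relation to K-stability is studied in \cite{LLS25}.

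A \emph{degeneration} is a filtration whose graded ring is finitely generated and reduced. It is \emph{K-semistable} if its cone has nonnegative Futaki invariant for all equivariant test configurations (Definition \ref{d-K}). The cone may be reducible and need not be $\bQ$-Gorenstein.

As in \cite{LX18}, we first prove an inequality on the cone and then carry it back to $X$ by taking initial ideals. The difficulty is that the initial filtration of an ideal is usually not finitely generated, so it is not a test configuration. In the klt case one gets around this with log canonical thresholds and the minimal model program. Here we show instead that $\sigma$ cannot increase under degeneration, and that any filtration can be approximated by ideals without increasing $\sigma$ in the limit.

\subsection{Minimizers and K-semistable degenerations}

The main theorem uses a pairing and a pseudo-distance on filtrations, both defined by colengths in Section \ref{ss-fil}. The pairing satisfies $0\le\langle F,G\rangle\le e(F)^{1/n}e(G)^{1-1/n}$.

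\begin{thm}\label{t-main}
Let $x\in(X,D)$ be any singularity.
\begin{enumerate}
\item A degeneration which minimizes $\EH$ is K-semistable.
\item If $F$ is a K-semistable degeneration, then every filtration $G$ satisfies
\begin{equation}\label{e-main}
\sigma(G)\ \ge\ \frac{\sigma(F)}{e(F)}\,\langle F,G\rangle .
\end{equation}
Hence $F$ minimizes $\EH$ if $\sigma(F)\le0$. This sign condition is automatic if $\Yam<0$.
\item Suppose $-\infty<\Yam<0$. If two filtrations satisfy $e(G_i)=1$ and $\EH(G_i)\le(1-\delta)\Yam$, then $\dist(G_1,G_2)\le C_n\sqrt\delta$, where $C_n$ depends only on $n$. In particular $\EH$ has at most one saturated minimizer up to rescaling.
\end{enumerate}
So if $\Yam<0$, a degeneration is K-semistable if and only if it is a minimizer, and there is at most one such degeneration up to rescaling.
\end{thm}

For example, $\Yam<0$ for the cone over any polarized manifold $(S,H)$ with $K_S\cdot H^{n-2}>0$.

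\subsection{Application to $\bQ$-Gorenstein singularities}

When $K_X+D$ is $\bQ$-Cartier, the sign condition can be removed and existence can be decided.

\begin{thm}\label{t-QG}
Assume that $K_X+D$ is $\bQ$-Cartier. Then a degeneration is K-semistable if and only if it minimizes $\EH$. Moreover:
\begin{enumerate}
\item If $(X,D)$ is klt at $x$, then $\Yam=\hvol(x,X,D)^{1/n}$. Up to rescaling, the minimizer of $\hvol$ is the only K-semistable degeneration.
\item If $(X,D)$ is lc but not klt at $x$, then $\Yam=0$. A K-semistable degeneration exists if and only if $\{x\}$ is an lc center.
\item If $x$ is an isolated point of the non-lc locus, there is exactly one K-semistable degeneration up to rescaling. It is $F^\lambda=\pi_*\cO_Y(\lfloor\lambda\Lambda\rfloor)$, where $\pi\colon Y\to X$ is the lc modification and $\Lambda=K_Y+B_Y-\pi^*(K_X+D)$. We have $\Yam=-(-\Lambda^n)^{1/n}$.
\item In the remaining case $\Yam=-\infty$, and no K-semistable degeneration exists.
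\end{enumerate}
\end{thm}

Case (1) uses the stable degeneration theorem. What it adds is that the competing cones are not assumed to be irreducible, normal, $\bQ$-Gorenstein or klt. In case (3), for an isolated singularity with $D=0$, the number $-\Lambda^n$ is the volume of Boucksom--de Fernex--Favre \cite{BdFF12}. Their volume and the normalized volume thus come from a single minimization problem.

\begin{rem}
One might hope that every singularity with finite $\Yam\neq0$ has a unique K-semistable degeneration. This is false on both counts. With $\Yam>0$, uniqueness fails by an example of Legendre (Example \ref{x-pos}). With $-\infty<\Yam<0$, existence fails (Example \ref{x-neg}). One question is left open. By Theorem \ref{t-main}(3), all normalized minimizing sequences have a common limit in the metric completion of the space of filtrations. We do not know whether this limit is always a filtration.
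\end{rem}

\subsection{Outline of the paper}

Part I proves Theorem \ref{t-main} and makes no use of the minimal model program. Section \ref{s-pre} sets up the invariants. Section \ref{s-app} proves the approximation theorem, by repeatedly differentiating an ideal. This theorem is a local analogue of the regularization conjecture of Boucksom--Jonsson \cite{BJ18} and of Li's conjecture on Fujita approximations \cite{Li21}. We understand that Trusiani has announced a proof of those conjectures for projective manifolds; we do not use it.

Section \ref{s-cone} treats K-semistable cones. That K-semistability restricts the singularities goes back to Odaka \cite{Oda13}. Section \ref{s-deg} proves semicontinuity and convexity of $\sigma$ and finishes the proof. The use of adjoint forms there is inspired by Berman--Berndtsson \cite{BB17}, and the use of the summation formula by Xu--Zhuang \cite{XZ21}.

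Part II proves Theorem \ref{t-QG}. The appendix contains the two examples.

\part{Arbitrary normal singularities}

\section{Preliminaries}\label{s-pre}

\noindent{\bf Notation and conventions.} We use the terminology of \cite{Kol13}, and $\ell$ denotes length. A model is a projective birational morphism $\pi\colon Y\to X$ with $Y$ normal. Cartier divisors are identified with their pullbacks. A divisor is \emph{vertical} if it is supported over $x$. For an ideal $\fb\neq0$, the divisor $L(\fb)\le0$ is defined on high models by $\fb\cO_Y=\cO_Y(L(\fb))$.

Log resolutions are required to principalize $\fm$ and to carry an ample exceptional divisor. These are cofinal among models, also equivariantly for a torus. Indeed the blowup of $\fb$ is dominated by that of $\fb\cdot{\rm Hom}(\fb,\cO_X)$, whose zero set has codimension at least two.

For a rational $n$-form $\theta$ we put $A_\theta(\ord_E)=1+\ord_E(\theta)$. Computing at the generic point of $E$ gives, for divisorial $v$,
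\begin{equation}\label{e-dlog}
A_{d\log f_1\wedge\dots\wedge d\log f_n}(v)\ge0,
\end{equation}
with equality if the $v$-initial forms of the $f_i$ are algebraically independent. Unless otherwise stated, $v$ runs over divisorial valuations centered at $x$.

\subsection{Filtrations}\label{ss-fil}

Let $(R,\fm)$ be the local ring of a closed point on a reduced algebraic scheme of pure dimension $n$. A \emph{filtration} is a decreasing, left continuous family of ideals $F=\{F^\lambda\}_{\lambda\in\bR}$ with $F^0=R$, $F^\lambda F^\mu\subset F^{\lambda+\mu}$, and
\[
\fm^{\lceil C\lambda\rceil}\subset F^\lambda\subset\fm^{\lceil\lambda/C\rceil}\qquad(\lambda>0)
\]
for some integer $C$. Its rescalings are the families $\{F^{\gamma\lambda}\}$. At a normal point, quasi-monomial valuations define filtrations by Izumi's inequality. By \cite{Cut14}, the limits
\[
e(F)=\lim n!\,\ell(R/F^m)/m^n=\lim e(F^m)/m^n
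\]
exist and agree. For an $(n-1)$-cycle $Z=\sum z_iZ_i$ put $e(F;Z)=\sum z_i\,e(F\cO_{Z_i})$.

A finite module $Q$ of dimension at most $d$ has $\ell(Q/F^\lambda Q)=O(\lambda^d)$. We use this freely to discard small kernels and cokernels. For $d=n-1$, d\'evissage gives
\begin{equation}\label{e-dev}
\ell(Q/F^\lambda Q)\le\big(e(F;[Q])+o(1)\big)\frac{\lambda^{n-1}}{(n-1)!},
\end{equation}
with equality when $Q=\cO_Z$ and $Z$ is reduced.

Put $\dist(F,G)=2e(F\cap G)-e(F)-e(G)$. This is a pseudo-distance (cf.\ \cite{Qi24}). Next define
\[
\rho(s)=\lim_{m\to\infty}\frac{n!}{m^n}\,\ell\big(R/(F^m+G^{sm})\big),\qquad
\langle F,G\rangle=\frac{n-1}{n}\int_0^\infty\rho(s)\,\frac{ds}{s^n}.
\]
The limit exists because $\{F^\lambda\cap G^{s\lambda}\}$ is a filtration. For $a,b>0$ we have
\begin{equation}\label{e-min}
\frac{n-1}{n}\int_0^\infty\min(a,s^nb)\,\frac{ds}{s^n}=a^{1/n}b^{1-1/n}.
\end{equation}
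As $\rho(s)\le\min(e(F),s^ne(G))$, it follows that
\begin{equation}\label{e-holder}
0\le\langle F,G\rangle\le e(F)^{1/n}e(G)^{1-1/n},\qquad\langle F,F\rangle=e(F).
\end{equation}
Replacing $G$ by $G'$ changes $\rho(s)$ by at most $s^n\dist(G,G')$, so the pairing is continuous in $G$. It is monotone in $F$. Rescaling $F$ or $G$ by $\gamma$ multiplies it by $\gamma$ or $\gamma^{n-1}$ respectively. Both $e$ and the pairing are unchanged on extending ideals to the normalization. Here and below, invariants of a disjoint union of germs are summed.

Suppose $R$ is normal. Let $v(F)=\inf_{\lambda>0} v(F^\lambda)/\lambda$. The \emph{saturation} of $F$ is
\[
\widetilde F^\lambda=\{f:\ v(f)\ge\lambda v(F)\text{ for all }v\}.
\]
By \cite{BLQ24}, filtrations $F\subset G$ have the same multiplicity if and only if they have the same saturation. Thus $\dist(F,G)=0$ if and only if $\widetilde F=\widetilde G$.

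For $\fa$ an $\fm$-primary ideal and $\gamma\in\bQ_{>0}$, let $L=\gamma L(\fa)$. We call $G^\lambda=\pi_*\cO_Y(\lfloor\lambda L\rfloor)$ the \emph{ideal filtration} of $\fa^\gamma$, with divisor $L$. It is a degeneration, and $e(G)=-L^n$. On a reduced ring, the ideal filtration of $\fa^\gamma$ is defined by restriction from the normalization.

\subsection{Intersection numbers}

Let $L$ be the divisor of an ideal filtration $G$ of a singularity, and $E$ a prime divisor on a high model. If $E$ is vertical then $E\cdot L^{n-1}\ge0$. We call $E$ a \emph{Rees divisor} when this number is positive. If $E$ is not vertical then $E\cdot L^{n-1}=-e(G;\pi_*E)$, which is zero for exceptional $E$.

\begin{lem}\label{l-cont}
Fix an integer $C$ and a $\bQ$-Cartier divisor $N$ on a model. There is $C'$ such that all divisors $L\ge L'\ge CL(\fm)$ of ideal filtrations satisfy
\[
|N\cdot L^{n-1}-N\cdot L'^{\,n-1}|\le C'(L^n-L'^{\,n})^{1/2}.
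\]
\end{lem}
\begin{proof}
Compactify $X$ and the models, and let $M$ be $C$ times the hyperplane class. An ideal containing $\fm^{Ck}$ is generated by polynomials of degree at most $Ck$. Hence $M+L$ and $M+L'$ are nef. Put $\Psi=L-L'$ and
\[
q_i(a,b)=a\cdot b\cdot(M+L)^i\cdot(M+L')^{n-2-i}\qquad(0\le i\le n-2).
\]
Then $q_i(M,M)=M^n$ and $q_i(M,\Psi)=0$. Writing $N$ as a difference of ample divisors, we see that $q_i(N,N)$ and $q_i(N,M)$ are bounded independently of $L,L'$. The Hodge index theorem gives $q_i(N,\Psi)^2\le -C''q_i(\Psi,\Psi)$. The difference to be estimated is $\sum q_i(N,\Psi)$, and
\[
-\sum q_i(\Psi,\Psi)=\Psi\cdot(L'^{\,n-1}-L^{n-1})\le\Psi\cdot L'^{\,n-1}\le L^n-L'^{\,n}.\qedhere
\]
\end{proof}

Apply the lemma to the inclusions $(F^m)^k\subset F^{mk}$. It shows that for any filtration the limit
\[
\mu_F(N)=\lim_{m\to\infty}N\cdot\big(L(F^m)/m\big)^{n-1}
\]
exists. Applied to $F^m\cap G^m$, it shows that $\mu_F(N)$ is $\dist$-continuous on filtrations with $F^\lambda\supset\fm^{\lceil C\lambda\rceil}$ for a fixed $C$. We have $\mu_F(N)\ge0$ when $N$ is effective and exceptional. A very general member $S$ of a free linear system contains no center of a Rees divisor of any $F^m$, $m\in\bN$. Therefore
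\begin{equation}\label{e-gen}
\mu_F(S)=-e(F;\pi_*S).
\end{equation}

\begin{defn}
We set $\sigma(F)=\sigma_{X,D}(F)=\sup_Y\mu_F(K_Y+B_Y)\in(-\infty,\infty]$, where $Y$ runs over log resolutions.
\end{defn}

If $Y'$ dominates $Y$, then $K_{Y'}+B_{Y'}-(K_Y+B_Y)$ is effective and exceptional. So the supremum is an increasing limit. For an ideal filtration $G$ with divisor $L$, and any log resolution $Y$,
\begin{equation}\label{e-ent}
\sigma(G)=\mu_G(K_Y+B_Y)+\sum_{E\ \rm Rees}A_{Y,B_Y}(E)\,(E\cdot L^{n-1})=\sigma_{X,0}(G)-e(G;D).
\end{equation}

\begin{lem}\label{l-RR}
Suppose $L$ is defined on a log resolution $Y$, and let $N$ be an integral divisor on $Y$. Then
\[
\ell\Big(\frac{H^0(N)}{H^0(N+\lfloor\lambda L\rfloor)}\Big)=\frac{e(G)}{n!}\lambda^n+\frac{(\frac12K_Y+\{\lambda L\}-N)\cdot L^{n-1}}{(n-1)!}\lambda^{n-1}+O(\lambda^{n-2}).
\]
\end{lem}
\begin{proof}
Compactify with $Y$ smooth, and take $M$ as above but sufficiently large. For $\lambda\gg0$ the length is $h^0(N+\lceil\lambda\rceil M)-h^0(N+\lceil\lambda\rceil M+\lfloor\lambda L\rfloor)$. The divisors $M$ and $M+L$ are semiample and big. Higher direct images under their birational contractions are supported in codimension at least two. So all higher cohomology is $O(\lambda^{n-2})$, and Riemann--Roch applies.
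\end{proof}

\subsection{Degenerations and K-semistability}\label{ss-deg}

Suppose $R_0=\gr_FR=\bigoplus F^\lambda/F^{>\lambda}$ is finitely generated. Define $\sigma^H(F)$ by
\begin{equation}\label{e-hilb}
\sum_\lambda\dim(\gr^\lambda_FR)\,e^{-t\lambda}=\frac{e(F)}{t^n}+\frac{\sigma^H(F)+e(F;D)}{2t^{n-1}}+O(t^{2-n})\qquad(t\to0^+).
\end{equation}
This makes sense for nonnormal $R$ and any $(n-1)$-cycle $D$.

The degrees of $R_0$ generate the character group of a torus $T$ acting on $X_0=\Spec R_0$. The grading is given by a Reeb vector $\xi$, that is, a linear form on characters which is positive on the nonzero weights. We also write $\xi$ for the filtration of $R_0$ by degree. If $D=\sum d_iD_i$, let $D_0=\sum d_i[\gr_F\cO_{D_i}]$. We call $(X_0,D_0,\xi)$ the \emph{cone} of $F$. On a fixed cone, $e$ and $\sigma^H$ are smooth functions of the Reeb vector \cite{CS18}.

Choose homogeneous generators of $R_0$, of positive degrees $\xi=(\xi_1,\dots,\xi_r)$, and lift them to $f_i\in R$. For $\xi'\in\bR^r_{>0}$, let $F_{\xi'}^\lambda$ be generated by the monomials in the $f_i$ of $\xi'$-weight at least $\lambda$. Then $F_\xi=F$, and $F^{(1+\epsilon)\lambda}\subset F_{\xi'}^\lambda\subset F^{\lambda/(1+\epsilon)}$ with $\epsilon\to0$ as $\xi'\to\xi$. The next fact is standard; compare \cite[Section 2.3]{LX18}.

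\begin{lem}\label{l-pert}
For $\xi'$ close to $\xi$ we have $\gr_{F_{\xi'}}R=\gr_{\xi'}R_0$, and likewise for each $\cO_{D_i}$.
\end{lem}
\begin{proof}
Write $\widehat R=\bC[[z]]/I$ and $J=\ini_\xi I$. Lift a finite homogeneous universal Gr\"obner basis of $J$ to $I$. For $\xi'$ near $\xi$ the lifts have the same $\xi'$-initial forms as the basis, so $\ini_{\xi'}J\subset\ini_{\xi'}I$. Refining by a monomial order gives two nested initial monomial ideals of $I$. These are equal by formal division. Hence $\ini_{\xi'}J=\ini_{\xi'}I$.
\end{proof}

In particular, rational Reeb vectors $\xi'$ of $T$ near $\xi$ give filtrations with the same $(X_0,D_0)$. We call them the \emph{rational approximations} of $F$. If $F$ jumps only at integers, then $X_0$ is the divisor $t=0$ in the variety $\cX=\Spec\bigoplus_{k\in\bZ}F^kt^{-k}$, which is normal when $X_0$ is reduced. So $X_0$ always has pure dimension $n$.

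\begin{lem}\label{l-fg}
Let $F$ be a filtration of a singularity with $\gr_FR$ finitely generated.
\begin{enumerate}
\item $\sigma^H(F)\ge\Yam\cdot\, e(F)^{1-1/n}$.
\item If $F$ is a degeneration and $G\supsetneq F$, then $e(G)<e(F)$. In particular $F$ is saturated.
\item If $F$ is a degeneration, then $\sigma^H(F)=\sigma(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
For ideal filtrations, $\sigma^H=\sigma$ follows from Lemma \ref{l-RR} with $N=0$, since each coefficient of $\{\lambda L\}$ has mean $1/2$.

(1) By continuity we may assume $F$ is rational. Then $F^{km}=(F^k)^m$ for some $k$ and all $m$. So $\widetilde F$ is the ideal filtration of $(F^k)^{1/k}$, and it has the same multiplicities as $F$ on $X$ and on $D$. As $F\subset\widetilde F$, we get $\sigma^H(F)\ge\sigma^H(\widetilde F)=\sigma(\widetilde F)$.

(2) Take $f\in G^b$ whose initial form $\bar f$ has degree $a<b$, and put $k=\lfloor m/2b\rfloor$. The ideal $\ini_FG^m$ contains $\bar f^kh$ whenever $m-kb\le\deg h<m-ka$. These elements have degree less than $m$. Restricting to a component where $\bar f\ne0$, we see that they span a space of dimension at least a positive multiple of $m^n$.

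(3) By (2), the rational approximations $F'$ are ideal filtrations. Let $v$ be a Rees valuation of $F'$ with $v(F')=1$. The image of $\gr_{F'}R\to\gr_vR$ has transcendence degree $n$. So some $n$ of the $f_i$ satisfy $v(f_i)=\xi_i'$ and have algebraically independent initial forms. For these, $v(f_i)<p\,v(\fm)$ with an integer $p$ independent of $F'$ and $v$.

Fix a log resolution $Y$ principalizing all the ideals $(f_i)+\fm^p$. Near the center of $v$ on $Y$, the chosen $f_i$ have vertical divisors. The wedge product of their logarithmic differentials is thus a local section of $K_Y+\lfloor B_Y\rfloor$. Equality in \eqref{e-dlog} forces $A_{Y,B_Y}(v)=0$. By \eqref{e-ent}, $\sigma^H(F')=\mu_{F'}(K_Y+B_Y)$. Let $F'\to F$, and note that such $Y$ are cofinal.
\end{proof}

A \emph{test configuration} of a cone is a $T$-invariant multiplicative $\bZ$-filtration $\eta$ of $R_0$ with finitely generated Rees algebra. Equivalently, it is given by integer weights $\eta_i$ on some homogeneous generators of positive degree.

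\begin{defn}\label{d-K}
The cone $(X_0,D_0,\xi)$ is \emph{K-semistable} if every test configuration satisfies
\[
\Fut(\eta)=\frac{d}{d\epsilon}\Big|_{\epsilon=0^+}\frac{\sigma^H(\xi+\epsilon\eta)}{e(\xi+\epsilon\eta)^{1-1/n}}\ \ge\ 0.
\]
\end{defn}

Up to a positive factor and the sign convention for $\eta$, this is the Futaki invariant of \cite{CS18}, with the usual boundary term. For special test configurations of log Fano cones it is that of \cite{LX18}, by Lemma \ref{l-val} below.

\section{The invariant $\sigma$ of a general filtration}\label{s-app}

\subsection{Approximation by ideals}

\begin{thm}\label{t-reg}
For every filtration $F$ of a singularity there are ideal filtrations $G_i$ with $\dist(G_i,F)\to0$ and $\limsup\sigma(G_i)\le\sigma(F)$. If a torus acts on $x\in(X,D)$ and preserves $F$, the $G_i$ can be taken invariant.
\end{thm}

The following lemma is needed because the singularity may not be isolated.

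\begin{lem}\label{l-tail}
Fix $C$ and an ideal $\fc\subset\fm$ with $\dim R/\fc\le n-2$. There is $C'$ such that for every integer $p\ge1$ and every ideal filtration with divisor $L\ge CL(\fm)$,
\[
\sum_{E\ \rm Rees}\big(\ord_E\fc-\ord_E(\fc+\fm^p)\big)(E\cdot L^{n-1})\le C'/p.
\]
\end{lem}
\begin{proof}
For $i\ge1$ let $L'=\frac{C+1}{i}L(\fc+\fm^i)$. There is a system of parameters with two members in $\fc$, so $-L'^{\,n}=O(i^{-2})$. Let $L''=\max(L,L')$, the divisor of the sum of suitable powers of the two ideals. If $E$ is vertical and $\ord_E\fc\ge i\ord_E\fm$, then $\ord_E(L-L')\ge\ord_E\fm$. Hence $L''=L$ near $E$ on a model where all three divisors are defined. Therefore
\[
\sum_{\ord_E\fc\ge i\ord_E\fm}\ord_E(\fm)\,(E\cdot L^{n-1})\le(L''-L')\cdot L''^{\,n-1}\le L''^{\,n}-L'^{\,n}\le-L'^{\,n}.
\]
Now sum over $i\ge p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-reg}]
In the equivariant case we use only equivariant resolutions, and replace $\sigma(F)$ by the supremum over these, which is no larger. All ideals below are then invariant.

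We may assume $\sigma(F)<\infty$. Fix $\delta>0$ and $Y$ with $\mu_F(K_Y+B_Y)>\sigma(F)-\delta$. Let $\mathcal T=T_Y(-\log\lfloor B_Y\rfloor)$ and $A=A_{Y,\lfloor B_Y\rfloor}$. Since $(Y,\lceil B_Y\rceil)$ is lc,
\[
A_{Y,B_Y}\le A\le C_0A_{Y,B_Y},
\]
where $C_0$ depends only on the coefficients of $D$. Choose an ample exceptional divisor $H\le0$ such that $\cO_Y(H)$ and $\mathcal T(H)$ are globally generated, and put $\fc=\pi_*\cO_Y(H)$. Global sections of $\mathcal T(H)$ are derivations of $R$ with values in $\fc$. For integers $p,k$ put $\fc_p=\fc+\fm^p$ and define $\fm$-primary ideals
\[
\fa_0=F^k,\qquad\fa_{j+1}=\fc_p\fa_j+\big(\partial f:\ f\in\fa_j,\ \partial\in H^0(\mathcal T(H))\big).
\]

\noindent{\bf Step 1.} We claim that
\begin{align}
0\le v(\fa_j)+v(\fc_p)-v(\fa_{j+1})&\le A(v)&&\text{for all }v,\label{e-up}\\
v(\fa_j)+v(\fc)-v(\fa_{j+1})&\ge A(v)/n&&\text{for Rees valuations $v$ of }\fa_j.\label{e-low}
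\end{align}
Near the center of $v$, choose a basis $d\log y_1,\dots,d\log y_n$ of $\mathcal T^\vee$, where some $y_i$ may be units. Let $\partial_i$ be the dual basis and $\theta=\bigwedge d\log y_i$, so that $A_\theta(v)=A(v)$. Replacing $y_i$ by $f$ turns $\theta$ into $(\partial_if/f)\theta$. By \eqref{e-dlog}, $v(\partial_if)\ge v(f)-A(v)$. This proves \eqref{e-up}.

If $v$ is a Rees valuation, general $f_1,\dots,f_n\in\fa_j$ have algebraically independent initial forms. Equality in \eqref{e-dlog} reads $v(\det(\partial_if_l))=n\,v(\fa_j)-A(v)$. So some entry has value at most $v(\fa_j)-A(v)/n$. As $\mathcal T(H)$ is globally generated, \eqref{e-low} follows.

\medskip\noindent{\bf Step 2.} Let $J=\epsilon k$ be a positive integer, with $\epsilon\le1/p$. Write $L_j=L(\fa_j)$, $H_p=L(\fc_p)$ and $\Psi_j=L_{j+1}-L_j-H_p\ge0$. For $j\le J$ we have $L_j\ge\underline L:=L_0+JH_p$. Mixed intersection numbers of nef vertical divisors are monotone, so for $j<J$
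\begin{equation}\label{e-gain}
L_{j+1}^n-L_j^n=\sum_{i=0}^{n-1}(H_p+\Psi_j)\cdot L_{j+1}^i\cdot L_j^{n-1-i}\ge nH_p\cdot\underline L^{n-1}+\Psi_j\cdot L_j^{n-1}.
\end{equation}

We now bound $L_j^n$ from above. By \eqref{e-up}, on a higher resolution $Y'$,
\[
L_j-L_0-jH_p\le jC_0\big(K_{Y'}+B_{Y'}-(K_Y+B_Y)\big).
\]
Also $\mu_F(L_0)\le-ke(F)$, because $L_0/k\le L(F^m)/m$ when $k\mid m$. Hence $\mu_F(L_j)\le-ke(F)+j(\mu_F(H_p)+C_0\delta)$. The Teissier--Rees--Sharp inequality for mixed multiplicities implies $L_j^n\le nL_j\cdot P^{n-1}-(n-1)P^n$ for the divisor $P$ of any ideal filtration. Take $P=kL(F^m)/m$ and let $m\to\infty$. We obtain
\begin{equation}\label{e-total}
L_j^n\le-k^ne(F)+njk^{n-1}\big(\mu_F(H_p)+C_0\delta\big).
\end{equation}

\noindent{\bf Step 3.} Sum \eqref{e-gain} over $j<J$ and use \eqref{e-total} for $j=J$. There is $j<J$ such that the ideal filtration $G$ of $\fa_j^{1/k}$ satisfies
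\[
\mu_G(\Psi_j)\le\frac{e(F^k)/k^n-e(F)}{\epsilon}+n\Big(\mu_F(H_p)-H_p\cdot(L_0/k+\epsilon H_p)^{n-1}\Big)+nC_0\delta .
\]
Let first $k\to\infty$ and then $\epsilon\to0$. The right side tends to $nC_0\delta$.

The ideal filtration with divisor $\underline L/k$ is contained in both $G$ and $\widetilde F$, and its multiplicity tends to $e(F)$. By \eqref{e-total}, $e(G)\ge e(F)-O(\epsilon)$. So $\dist(G,F)\to0$. Moreover $L_j/k\ge CL(\fm)$, with $C$ depending only on $F$. By \eqref{e-ent}, \eqref{e-low} and Lemmas \ref{l-tail} and \ref{l-cont},
\[
\sigma(G)\le\mu_G(K_Y+B_Y)+n\mu_G(\Psi_j)+nC'/p\le\sigma(F)+n^2C_0\delta+nC'/p+o(1).
\]
Taking $\delta$ small and then $p$ large proves the theorem.
\end{proof}

\subsection{A length formula}

Write $\omega=\omega_X$ for the stalk at $x$ of $\pi_*\cO_Y(K_Y)$, where $Y$ is any resolution. Put
\[
\cJ^\lambda(G)=\{\theta\in\omega:\ A_\theta(v)\ge\lambda v(G)\text{ for all }v\}\supset G^\lambda\omega .
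\]
The multiplier module $\cJ(\prod\fb_i^{\gamma_i})\subset\omega$ of $\fm$-primary ideals is defined by the conditions $A_\theta(v)>\sum\gamma_iv(\fb_i)$. We need two known facts:
\begin{gather}
\theta\in\cJ^\lambda(G),\ 0<\lambda'<\lambda\quad\Longrightarrow\quad\theta\in\cJ\big((G^k)^{\lambda'/k}\big)\text{ for some }k,\label{e-JM}\\
\cJ\big((\fb_1+\dots+\fb_r)^\gamma\big)=\sum_{\gamma_1+\dots+\gamma_r=\gamma}\cJ\Big(\prod\fb_i^{\gamma_i}\Big).\label{e-sum}
\end{gather}
The first is the formula $\lim_k k\lct^{\mathfrak q}(\fa_k)=\inf_E(A(E)+\ord_E\mathfrak q)/\ord_E(\fa_\bullet)$ of \cite{JM12}, applied on $Y$ with $\mathfrak q$ the ideal of ${\rm div}(\theta)$. The second is proved in \cite{JoM08} for normal $\bQ$-Gorenstein varieties, in terms of multiplier ideals. For general $X$, apply it on the double cover branched along a general member of $|-2K_X|$, which is normal with Cartier canonical divisor, and take invariant forms.

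\begin{prop}\label{p-len}
Assume $D$ is reduced, with ideal $I\subset R$. For every filtration $G$,
\[
\sigma(G)\le\liminf_{\lambda\to\infty}\frac{(n-1)!}{\lambda^{n-1}}\Big(\ell\big(I/(I\cap G^\lambda)\big)-\ell\big(\omega/\cJ^\lambda(G)\big)\Big).
\]
For an ideal filtration the limit exists and equals $\sigma(G)$.
\end{prop}
\begin{proof}
On a log resolution write $B_Y=E+B'$, where $E$ is the vertical part. For an ideal filtration whose divisor is defined on $Y$, we have $\cJ^\lambda(G)=H^0(K_Y+E+\lfloor\lambda L\rfloor)$ for $\lambda>0$. The last assertion follows from Lemma \ref{l-RR} with $N=-\pi_*^{-1}D$ and $N=K_Y+E$.

For general $G$, fix $Y$ and a sequence $\lambda\to\infty$. Let $\mathcal K_\lambda=G^\lambda\cO_Y\cap\cO_Y(-B')$ and
\[
\ell_\lambda(N)=\ell\big(H^0(N-B')/H^0(\mathcal K_\lambda(N))\big).
\]
Directly from the definitions, $\ell_\lambda(0)\le\ell(I/(I\cap G^\lambda))$ and $\ell_\lambda(K_Y+B_Y)\ge\ell(\omega/\cJ^\lambda(G))$. Since $K_Y+B_Y$ is a difference of very ample divisors, it suffices to show that for $H$ very ample
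\[
\ell_\lambda(N)-\ell_\lambda(N-H)=\big(-\mu_G(H)+o(1)\big)\lambda^{n-1}/(n-1)!.
\]

Fix $0\ne g\in H^0(-N)$, and let $S\in|H|$ be very general. Then $S$ contains no associated point of any $\cO_Y/\mathcal K_\lambda$. So the left side equals $\ell(Q/Q_\lambda)$, where $Q=H^0(N-B')/H^0(N-B'-S)$ and $Q_\lambda$ is the image of $H^0(\mathcal K_\lambda(N))$. The module $Q$ has rank one on $Z=\pi(S)$, and $Q_\lambda\supset G^\lambda Q$. Thus \eqref{e-dev} and \eqref{e-gen} give the upper bound.

For the lower bound, multiplication by $g$ defines a generically surjective map $Q\to\cO_Z$. It sends $Q_\lambda$ into $\overline{G^\lambda}\cO_Z$, where the bar denotes integral closure. This graded family of ideals also has multiplicity $e(G;Z)$, and we are done.
\end{proof}

\section{K-semistable cones}\label{s-cone}

In this section $(X_0,D_0,\xi)$ is the cone of a K-semistable degeneration, $c=\sigma^H(\xi)/e(\xi)$, and $V\to X_0$ is the normalization. Each component of $V$ is a normal cone, which we localize at its vertex.

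\subsection{From Futaki invariants to a global inequality}

\begin{lem}\label{l-int}
Every $T$-invariant ideal filtration $G$ of $R_0$ satisfies $\sigma^H(G)\ge c\,\langle\xi,G\rangle$.
\end{lem}
\begin{proof}
Rescale $G$ so that it jumps only at integers. The ring $\gr_GR_0$ is graded by pairs $\beta=(\alpha,k)$, where $\alpha$ is a character of $T$. The linear forms $\xi(\beta)=\xi(\alpha)$ and $\eta(\beta)=k$ are positive on its nonzero weights. Pass to an initial monomial ideal and take a Stanley decomposition. The weights, counted with multiplicity, then split into finitely many families
\[
\{\beta_0+m\cdot w:\ m\in\bN^r\},\qquad r\le n,
\]
where $w=(w_1,\dots,w_r)$ consists of nonzero weights. The same holds for each component of $D_0$, with $r\le n-1$.

Let $\varphi$ be a continuous, homogeneous, piecewise linear function of $\beta$ which is positive on the weight cone minus the origin. For a family with $r=n$ put $\beta_1=\beta_0-\frac12\sum w_i$. The midpoint rule gives
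\[
\sum_me^{-t\varphi(\beta_0+m\cdot w)}=t^{-n}\int_{\bR^n_{\ge0}}e^{-\varphi(y\cdot w+t\beta_1)}dy+O(t^{2-n}).
\]
Indeed the relative error on a unit cube is $O(t^2)$ where $\varphi$ is linear. It is $O(t)$ on the other cubes, which lie along finitely many hyperplanes.

Expand in $t$ and integrate radially. Writing $\mathbb E$ for the average over the simplex with vertices $w_i$, the family contributes
\[
t^{-n}\,\mathbb E[\varphi^{-n}]+\frac{t^{1-n}}{n-1}\,\mathbb E[\partial_{\beta_1}\varphi^{1-n}]+o(t^{1-n}),
\]
where $\partial_{\beta_1}$ is the one-sided derivative. A family with $r=n-1$ contributes $t^{1-n}\mathbb E[\varphi^{1-n}]+o(t^{1-n})$. So the coefficients in \eqref{e-hilb} for the weight function $\varphi$ have the form
\[
e(\varphi)=\int\varphi^{-n}d\nu,\qquad\sigma^H(\varphi)=\mathcal S(\varphi^{1-n}).
\]
Here $\nu$ is a measure on finitely many simplices, and $\mathcal S$ is a fixed linear combination of averages of a function and of its directional derivatives.

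Let $\psi=\min_i\psi_i$, where $\psi_i(\alpha,k)=\zeta_i(\alpha)+a_ik$ are finitely many integral linear forms with $a_i>0$. Give an element of weight $\alpha$ and $G$-order $k$ the order $\psi(\alpha,k)$. This filtration is multiplicative, because $\psi$ is superadditive and increasing in $k$. On each rational cone of degrees $(\alpha,p)$ where $(p-\zeta_i(\alpha))/a_i$ is the largest, its Rees algebra agrees with the finitely generated Rees algebra of $\psi_i$. By Gordan's lemma it is a test configuration.

Differentiating the formulas above at $\varphi=\xi+\epsilon\psi$, we find that $\Fut(\psi)\ge0$ means
\begin{equation}\label{e-lin}
\mathcal S(u)\ge c\int u\,\xi^{-1}d\nu,\qquad u=-\xi^{-n}\psi.
\end{equation}
By scaling this also holds for rational $\psi_i$. The function $-\xi^n\eta^{1-n}$ is smooth, concave, homogeneous of degree one and increasing in $k$ on $\{\xi>0,\eta>0\}$. So it is a locally uniform limit of such functions $\psi$. By concavity the directional derivatives converge locally uniformly too. Hence \eqref{e-lin} holds for $u=\eta^{1-n}$, that is,
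\[
\sigma^H(G)\ge c\int\xi^{-1}\eta^{1-n}d\nu.
\]
Finally $\rho(s)=\int\min(\xi^{-n},s^n\eta^{-n})d\nu$, so the integral is $\langle\xi,G\rangle$ by \eqref{e-min}.
\end{proof}

\subsection{Passing to the normalization}

Call $(X_0,D_0)$ \emph{nodal} if $X_0$ has at worst nodes in codimension one, the coefficients of $D_0$ are at most one, and no component of $D_0$ lies in the singular locus. In this case we write $B=\Gamma+D_0$ on $V$, where $\Gamma$ is the conductor divisor.

\begin{prop}\label{p-cone}
The pair $(X_0,D_0)$ is nodal, and $\sigma^H(\xi)=\sigma_{V,B}(\xi)$. On each component of $V$, every $T$-invariant filtration satisfies $\sigma_{V,B}(G)\ge c\,\langle\xi,G\rangle$.
\end{prop}
\begin{proof}
Consider the cycle $Z=2[\cO_V/R_0]+D_0=\sum z_PP$. Let $r_P$ be the number of branches of $X_0$ along $P$. For now, define $B$ by giving the divisors over $P$ the coefficient $\min(1,z_P/r_P)$. If $X_0$ is singular along $P$, the length of $\cO_V/R_0$ there is at least $\max(1,r_P-1)$. Then $z_P\ge r_P$, with equality only for a node not contained in $D_0$.

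Let $Z'\ge0$ be $Z$ minus the pushforward of $B$. The divisors of $V$ over $Z'$ or over the singular locus lie in $\lfloor B\rfloor$. If $Z'=0$, then $(X_0,D_0)$ is nodal and $B=\Gamma+D_0$.

An ideal filtration $G$ of $R_0$ is restricted from an ideal filtration $G_V$ of $V$, whose Rees algebra is finite over that of $G$. So $G_V$ induces a good filtration on $\cO_V/R_0$. Additivity of Hilbert series and \eqref{e-ent} give
\begin{equation}\label{e-glue}
\sigma^H(G)=\sigma_{V,0}(G_V)-e(G;Z)=\sigma_{V,B}(G_V)-e(G;Z').
\end{equation}

Now let $\fa\subset\cO_V$ be an invariant ideal cosupported at the vertices. Let $\fd$ be the product of $\fm$, the conductor ideal and $\cO_V(-\lfloor B\rfloor)$. It is an ideal of both $\cO_V$ and $R_0$. Choose $p$ with $\fm^p\cO_V\subset\fa$, and let $G_k$ be the ideal filtration of $\fb_k^{1/k}$, where
\[
\fb_k=\fd\fa^k+\fm^{pk}\subset R_0 .
\]
For a nonzerodivisor $g\in\fd$ we have
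\[
\ell(\cO_V/\fb_k^j\cO_V)\le\ell(\cO_V/\fa^{kj})+j\,\ell\big(\cO_V/(g,\fm^{pkj})\big).
\]
As $\fb_k\subset\fa^k$, it follows that $(G_k)_V$ converges to the ideal filtration of $\fa$.

On a log resolution $Y$ of $(V,B,\fa,\fd)$, the ideal $\fb_k\cO_Y$ is monomial for $\lfloor B_Y\rfloor$. Its Rees divisors are therefore lc places of $(Y,B_Y)$. By \eqref{e-ent} and Lemma \ref{l-cont}, $\sigma_{V,B}((G_k)_V)\to\sigma_{V,B}(\fa)$. Since $\fd$ vanishes on $Z'$, Lemma \ref{l-int} and \eqref{e-glue} yield
\[
\sigma_{V,B}(\fa)-p^{n-1}e(\fm;Z')\ge c\,\langle\xi,\fa\rangle .
\]
Letting $p\to\infty$ shows that $Z'=0$. The equality $\sigma^H(\xi)=\sigma_{V,B}(\xi)$ then follows from \eqref{e-glue} for rational Reeb vectors, by continuity and Lemma \ref{l-fg}(3).

To isolate one component of $V$, raise $\fa$ to a high power on that component only. Theorem \ref{t-reg} then extends the inequality from ideals to all invariant filtrations.
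\end{proof}

\section{Degenerations and minimizers}\label{s-deg}

\subsection{Semicontinuity}

\begin{prop}\label{p-semi}
Let $F$ be a degeneration with integer jumps and nodal cone. Let $G$ be an ideal filtration of $R$, and $G_0^\lambda=\ini_FG^\lambda$. Then
\[
\sigma_{X,D}(G)\ge\sigma_{V,B}(G_0\cO_V).
\]
\end{prop}
\begin{proof}
Let $\cX\to\bA^1$ be the family of Section \ref{ss-deg}. Take a log resolution $\cY$ on which the strict transform $Y_0$ of $X_0$ is smooth. The graded module $W=H^0(K_\cY)$ satisfies $W[t^{-1}]=\omega_X[t^{\pm1}]$. So it is the Rees module of a good filtration of $\omega_X$, with associated graded module $W_0=W/tW$. Let $\cJ_0^\lambda\subset W_0$ be the image of $W\cap\cJ^\lambda(G)[t^{\pm1}]$. Then
\[
\ell(W_0/\cJ^\lambda_0)=\ell(\omega_X/\cJ^\lambda(G)),\qquad\cJ_0^\lambda\supset G_0^\lambda W_0 .
\]

By Grauert--Riemenschneider vanishing, $\omega_V=H^0(K_\cY+Y_0)/W$. Multiplication by $t$ therefore embeds $\omega_V$ in $W_0$, independently of $\cY$. At a codimension one point of $X_0$, the variety $\cX$ is smooth or has a transversal singularity $yz=t^k$. There $W_0$ is the dualizing module of $X_0$. Hence $[W_0/\omega_V]$ is the reduced double locus $\overline\Gamma$.

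We claim that $\cJ^\lambda(G_0\cO_V)\subset\cJ^\lambda_0$. Choose $\lambda'<\lambda$ such that $\cJ^{\lambda'}(G)=\cJ^\lambda(G)$. Given $\theta_0\in\cJ^\lambda(G_0\cO_V)$, take $k$ as in \eqref{e-JM} and put $\gamma=\lambda'/k$. The ideal $\mathfrak A=\cO_\cX\cap G^k[t^{\pm1}]$ restricts to $G_0^k$ on $X_0$. We may assume that $\mathfrak A\cO_\cY=\cO_\cY(-Z)$, with $Z+Y_0$ having simple normal crossing support. Then $\theta_0$ is a section of $K_{Y_0}-\lfloor\gamma Z\rfloor|_{Y_0}$. Kawamata--Viehweg vanishing gives $H^1(K_\cY-\lfloor\gamma Z\rfloor)=0$. So $\theta_0$ lifts to a section $\theta$ of $K_\cY+Y_0-\lfloor\gamma Z\rfloor$. Now $t\theta\in W\cap\cJ^{\lambda'}(G)[t^{\pm1}]$, which proves the claim. With \eqref{e-dev} we get
\[
\ell(\omega_X/\cJ^\lambda(G))\le\ell\big(\omega_V/\cJ^\lambda(G_0\cO_V)\big)+\big(e(G_0;\overline\Gamma)+o(1)\big)\frac{\lambda^{n-1}}{(n-1)!}.
\]

Let $D'\le\lceil D_0\rceil$ be reduced, and $I=\cO_V(-\Gamma-D')$. Then $I\cap R_0$ is the ideal of $\overline\Gamma+D'$, and it agrees with $I$ in codimension one. Therefore
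\[
\ell(R/G^\lambda)=\ell(R_0/G_0^\lambda)\ge\ell\big(I/(I\cap G_0^\lambda\cO_V)\big)+\big(e(G_0;\overline\Gamma+D')+o(1)\big)\frac{\lambda^{n-1}}{(n-1)!}.
\]
Subtract the two estimates, and apply Proposition \ref{p-len} on $X$ and on $V$:
\[
\sigma_{X,0}(G)\ge\sigma_{V,\Gamma+D'}(G_0\cO_V)+e(G_0;D').
\]
The divisor $D_0$ is a convex combination of such $D'$, and $\sigma$ is convex in the boundary. So the same inequality holds for $D_0$. Finally $(G_0^k)^j\gr_F\cO_{D_i}\subset\ini_F((G^k)^j\cO_{D_i})$, whence $e(G_0;D_0)\ge e(G;D)$. We conclude by \eqref{e-ent}.
\end{proof}

\subsection{K-semistability and minimization}

\begin{proof}[Proof of Theorem \ref{t-main}(1)]
Present a test configuration by weights $\eta_i$ on homogeneous generators. By Lemma \ref{l-pert}, for small $\epsilon>0$ the filtration $F_{\xi+\epsilon\eta}$ of $R$ has the same $e$ and $\sigma^H$ as the filtration $\xi+\epsilon\eta$ of $R_0$. By Lemma \ref{l-fg}, the quotient in Definition \ref{d-K} is at least $\Yam$, with equality at $\epsilon=0$. Hence $\Fut(\eta)\ge0$.
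\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(2)]
By Lemma \ref{l-fg}(3), $c=\sigma(F)/e(F)$. Let $F'$ be a rational approximation, with Reeb vector $\xi'$. By Proposition \ref{p-cone}, the cone is nodal, and
\begin{equation}\label{e-V}
\sigma_{V,B}(G)\ge c'\langle\xi',G\rangle
\end{equation}
for all $T$-invariant filtrations $G$ on $V$, where $c'\to c$ as $\xi'\to\xi$.

We show that homogeneity for $\xi'$ alone suffices. Choose integral Reeb vectors $\zeta_1,\dots,\zeta_r$ generating $T$, with $\zeta_1$ proportional to $\xi'$. Suppose \eqref{e-V} holds for filtrations homogeneous for $\zeta_1,\dots,\zeta_{i+1}$, where $i\ge1$. Let $G$ be an ideal filtration homogeneous for $\zeta_1,\dots,\zeta_i$. Passing to $\ini_{\zeta_{i+1}}G$ preserves $\langle\xi',G\rangle$. It does not increase $\sigma$, by Proposition \ref{p-semi} for the trivial degeneration $\zeta_{i+1}$ of $(V,B)$. So \eqref{e-V} holds for $G$. By Theorem \ref{t-reg} it holds for all filtrations homogeneous for $\zeta_1,\dots,\zeta_i$. Descending induction reaches $i=1$.

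Now let $G$ be an ideal filtration of $R$ and $G_0=\ini_{F'}G$. The initial ideal of $F'^m+G^{sm}$ is $\xi'^m+G_0^{sm}$. Hence Proposition \ref{p-semi} gives
\[
\sigma(G)\ge\sigma_{V,B}(G_0\cO_V)\ge c'\langle\xi',G_0\rangle=c'\langle F',G\rangle .
\]
Letting $\xi'\to\xi$ proves \eqref{e-main} for ideal filtrations, and Theorem \ref{t-reg} gives the general case.

If $c\le0$, then \eqref{e-main} and \eqref{e-holder} give $\EH(G)\ge\EH(F)$. If $c>0$, they give $\Yam\ge0$.
\end{proof}

\subsection{Uniqueness without finite generation}

The function $\varphi(a,b)=(a^{1-n}+b^{1-n})^{-1/(n-1)}$ is increasing, concave, homogeneous of degree one, and comparable to $\min(a,b)$. So two filtrations $G_1,G_2$ define a filtration
\[
(G_1\oplus G_2)^\lambda=\sum_{\varphi(a,b)\ge\lambda}G_1^a\cap G_2^b\qquad(\lambda>0).
\]

\begin{prop}\label{p-conv}
For ideal filtrations, $\sigma(G_1\oplus G_2)\le\sigma(G_1)+\sigma(G_2)$.
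\end{prop}
\begin{proof}
The left side is convex in $D$ and the right side is affine. So we may assume $D$ is reduced, with ideal $I$. Put $G=G_1\oplus G_2$ and $\cJ_i^\lambda=\cJ^\lambda(G_i)$. We first show that
\begin{equation}\label{e-incl}
\cJ^\lambda(G)\subset\sum_{\varphi(a,b)\ge\lambda}\cJ_1^a\cap\cJ_2^b .
\end{equation}
Let $\lambda'<\lambda$. Write $G^k$ as a finite sum of ideals $\fb_i=G_1^{a_i}\cap G_2^{b_i}$ with $\varphi(a_i,b_i)\ge k$. By \eqref{e-JM} and \eqref{e-sum}, for suitable $k$ a given element of $\cJ^\lambda(G)$ is a sum of elements of modules
\[
\cJ\Big(\prod\fb_i^{\gamma_i}\Big)\subset\cJ_1^{\sum\gamma_ia_i}\cap\cJ_2^{\sum\gamma_ib_i},\qquad\sum\gamma_i=\lambda'/k .
\]
By concavity $\varphi(\sum\gamma_ia_i,\sum\gamma_ib_i)\ge\lambda'$. Since the jumps are discrete, \eqref{e-incl} follows.

Two filtrations of a finite dimensional vector space have a common adapted basis. Thus the two filtrations of $I$, and those of $\omega$, each determine a discrete multiset of pairs of orders $(a,b)$, which we call the joint spectrum. Both spectra lie in a sector $C^{-1}a\le b\le Ca$. Let $\tau$ be the counting measure for $I$ minus that for $\omega$, omitting the origin. Then
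\begin{equation}\label{e-tau}
\tau\big([0,a)\times[0,b)\big)=O(U^{n-1})\qquad\text{for }a,b\le U,\ U\ge1.
\end{equation}
Indeed there are maps $I\to\omega$ and $\omega\to I$ which respect both filtrations and have cokernels of dimension at most $n-1$. They are given by multiplication by nonzero sections of $K_Y$ and of $-(K_Y+B_Y)$, on a resolution carrying the divisors of $G_1$ and $G_2$.

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $f_U(\lambda)=\lambda^{1-n}\chi(\lambda/U)$. Integration by parts, Proposition \ref{p-len} and \eqref{e-incl} give
\[
\frac{(n-2)!}{\log U}\int\big(f_U(a)+f_U(b)\big)d\tau\to\sigma(G_1)+\sigma(G_2),\qquad
\liminf_{U\to\infty}\frac{(n-2)!}{\log U}\int f_U(\varphi)\,d\tau\ge\sigma(G).
\]
By the choice of $\varphi$, the function $f_1(\varphi)-f_1(a)-f_1(b)$ vanishes near the origin. On the sector it therefore agrees with a smooth function $h$ with compact support in the open quadrant. The difference of the two integrals above is $U^{1-n}\int h(a/U,b/U)\,d\tau$. Integrating by parts in both variables and using \eqref{e-tau}, we see that it is $O(1)$. The proposition follows.
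\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(3)]
By Theorem \ref{t-reg} we may assume that the $G_i$ are ideal filtrations, rescaled by real factors so that $e(G_i)=1$. The proof of Proposition \ref{p-conv} is unaffected by such factors. As $\Yam<0$, it gives
\[
e(G_1\oplus G_2)^{1-1/n}\ge2(1-\delta).
\]
Since the limits $\rho(s)$ exist, the rescaled joint spectrum of $R$ converges to a homogeneous measure of degree $n$. So there is a measure $\nu$ on a segment such that $G_1$, $G_2$, $G_1\oplus G_2$ and $G_1\cap G_2$ have multiplicities $\int\psi^{-n}d\nu$, for $\psi=a$, $b$, $\varphi$ and $\min(a,b)$ respectively.

Let $q=n/(n-1)\in(1,2]$. Then $u_1=a^{1-n}$ and $u_2=b^{1-n}$ are unit vectors in $L^q(\nu)$, and $\|u_1+u_2\|_q\ge2(1-\delta)$. The modulus of convexity of $L^q$ is quadratic, so $\|u_1-u_2\|_q\le C_n'\sqrt\delta$. Finally
\[
\dist(G_1,G_2)=\int|u_1^q-u_2^q|\,d\nu\le2q\,\|u_1-u_2\|_q .
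\]
The last sentence of the theorem follows because degenerations are saturated.
\end{proof}

\part{$\bQ$-Gorenstein singularities}

\section{Existence of K-semistable degenerations}\label{s-QG}

Until the end of the proof of Theorem \ref{t-QG}, we assume $K_X+D$ is $\bQ$-Cartier and write $A=A_{X,D}$. For an ideal filtration we then have
\begin{equation}\label{e-QG}
\sigma(G)=\sum_{E\ \rm Rees}A(E)\,(E\cdot L^{n-1}).
\end{equation}

\subsection{Comparison with the normalized volume}

\begin{lem}\label{l-val}
If $v$ is quasi-monomial and centered at $x$, then $\sigma(v)=A(v)\,e(v)$.
\end{lem}
\begin{proof}
Let $\fb\subset\fm$ have zero set of codimension at least two. Take $f\in\fb$ very general, so that ${\rm div}f$ is reduced and $v(f)=v(\fb)$. The valuation ideals satisfy
\[
\ell\big(R/(f,\fa_\lambda)\big)=\ell(R/\fa_\lambda)-\ell(R/\fa_{\lambda-v(f)}).
\]
Summing gives $e(v;{\rm div}f)=e(v)v(\fb)$. By \eqref{e-gen}, $\mu_v(N)=e(v)v(N)$ for $N=L(\fb)$. These divisors span the exceptional divisors on our log resolutions. Apply this to $N=K_Y+B_Y-\pi^*(K_X+D)$, for which $v(N)=A(v)$ when $Y$ is high enough.
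\end{proof}

\begin{prop}\label{p-pos}
Let $F$ be a K-semistable degeneration with $\sigma(F)>0$. Then $(X,D)$ is klt at $x$, and $F$ is a K-semistable valuation in the sense of \cite{LX18}.
\end{prop}
\begin{proof}
Let $(V_i,B_i)$ be the components of $(V,B)$, with invariants $e_i$ and $\sigma_i$. Proposition \ref{p-cone} gives $\sigma_i(\xi)\ge c\,e_i(\xi)$, with equality after summing over $i$. So $\sigma_i(\xi)=c\,e_i(\xi)$ for every $i$.

\medskip\noindent{\bf Step 1.} \emph{Some $K_{V_i}+B_i$ is $\bQ$-Cartier.}
Let $\theta$ generate $r(K_X+D)$. Let $\xi'$ be rational and close to $\xi$, and let $(\cX,\cD)$ be the family of an integral multiple $q\xi'$. As a rational section of $r(K_\cX+X_0+\cD)$, the form $\theta\wedge(dt/t)^{\otimes r}$ has divisor $r\sum a_iX_{0,i}$ for some $a_i\in\frac1r\bZ$.

Multiply this form by $t^{-ra_i}$ and take the residue on $V_i$. We get a generator of $r(K_{V_i}+B_i+B_i')$ of $\xi'$-weight $ra_i/q$, where $rB'_i$ is integral. Since the cone is nodal, adjunction in codimension one shows that $B_i'\ge0$ if $a_i$ is maximal, and $B_i'\le0$ if $a_i$ is minimal. The log discrepancy of $\xi'$ for $(V_i,B_i+B_i')$ is $a_i/q$. Hence
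\[
\sigma_i(\xi')-e(\xi';B_i')=(a_i/q)\,e_i(\xi').
\]
With $a_i$ maximal and $a_j$ minimal, this gives
\[
e(\xi';B'_i)\le\sigma_i(\xi')-e_i(\xi')\,\sigma_j(\xi')/e_j(\xi').
\]
The right side tends to $0$ as $\xi'\to\xi$. On the other hand, $e(\xi';P)$ has a positive lower bound for all prime divisors $P$ through the vertex. So $B_i'=0$ for $\xi'$ close to $\xi$. Say $i=1$.

\medskip\noindent{\bf Step 2.} \emph{$(V_1,B_1)$ is klt.}
By Lemma \ref{l-val}, $\xi$ has log discrepancy $c>0$ on this pair. Suppose there is a $T$-invariant divisorial valuation $w$ over $V_1$ with log discrepancy at most $0$. Its twist
\[
v\Big(\sum f_\alpha\Big)=\min_\alpha\big(w(f_\alpha)+\xi(\alpha)\big)
\]
is quasi-monomial and centered at the vertex. Log discrepancies add under twisting (cf.\ \cite[Section 3.2.3]{LX18}), so $\sigma_1(v)\le c\,e_1(v)$.

The filtration $v$ strictly contains $\xi$, so $e_1(v)<e_1(\xi)$ by Lemma \ref{l-fg}(2). For the pair $(\xi,v)$ we have $\rho(s)\ge\min(1,s^n)e_1(v)$ for all $s$, and $\rho(s)=e_1(\xi)$ for large $s$. Thus $\langle\xi,v\rangle>e_1(v)$. This contradicts Proposition \ref{p-cone}.

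\medskip\noindent{\bf Step 3.}
By Step 2, $V_1$ has no conductor divisor. By Grothendieck's connectedness theorem, the principal divisor $X_0$ in the normal variety $\cX$ is connected in codimension one at the vertex. Hence $V=V_1$, and $K_\cX+X_0+\cD$ is $\bQ$-Cartier. Inversion of adjunction shows that $(\cX,X_0+\cD)$ is plt near $X_0$, so $X_0$ is normal \cite[Theorems 4.9 and 4.16]{Kol13}.

Therefore $(X_0,D_0)$ is klt, and so is $(X,D)$ at $x$. As $R_0$ is an $n$-dimensional domain, $F$ is a quasi-monomial valuation \cite[Section 2.3]{LX18}. Definition \ref{d-K} covers in particular all special test configurations.
\end{proof}

\subsection{The four cases}

\begin{proof}[Proof of Theorem \ref{t-QG}]
By Theorem \ref{t-reg}, $\Yam$ can be computed on ideal filtrations.

(1) For an ideal, \eqref{e-QG} gives $\sigma(\fa)\ge\lct(\fa)\,e(\fa)$. By \cite{Liu18}, the infimum of $\lct(\fa)^ne(\fa)$ is $\hvol(x,X,D)$. Together with Lemma \ref{l-val}, this gives $\Yam=\hvol(x,X,D)^{1/n}$. The minimizer of $\hvol$ exists and is a degeneration \cite{Blu18,Xu20,XZ25}, so it is K-semistable by Theorem \ref{t-main}(1). Any K-semistable degeneration has $\sigma>0$. It therefore minimizes $\hvol$, by Proposition \ref{p-pos} and \cite[Theorem 1.3]{LX18}, and is unique by \cite{XZ21}.

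The first assertion of the theorem now follows in all cases. For $\sigma(F)\le0$ use Theorem \ref{t-main}. For $\sigma(F)>0$ use Theorem \ref{t-main}(1), Proposition \ref{p-pos} and case (1).

For (2) and (4) we use the following valuations. Let $E_1$ be a nonvertical component of $B_Y$ whose image contains $x$. It meets a vertical component $E_2$. Let $v_p$ be the monomial valuation with weights $(1,1/p)$ along $E_1,E_2$.

(2) By \eqref{e-QG}, $\Yam\ge0$. Suppose $\{x\}$ is not an lc center, and choose $E_1$ with $A(E_1)=0$. Then $A(v_p)=O(1/p)$. The valuation ideals of $v_p$ contain $(g^{\lceil\lambda\rceil})+\fm^{\lceil p\lambda\rceil}$, where $g\neq0$ vanishes on $E_1$, so $e(v_p)=O(p^{n-1})$. Hence $\Yam=0$. Moreover $\lct(\fm)>0$, so \eqref{e-QG} and rational approximation give $\sigma(F)>0$ for every degeneration. None of them is a minimizer.

Suppose instead that $\{x\}$ is an lc center. Take a $\bQ$-factorial dlt modification $(Y,B_Y)$ with a vertical component $E$ of $B_Y$. By \cite[Theorem 1.1]{Bir12}, the pair $(Y,B_Y-E)$ has a good minimal model over $X$. On its ample model, the transform of $-E$ is ample and vertical, and every exceptional divisor is an lc place. The corresponding ideal filtration has $\sigma=0$, so it is a minimizer.

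(3) The lc modification exists by \cite{OX12}. The pair $(Y,B_Y)$ is lc, and $\Lambda$ is ample, vertical and nonzero. So $F$ is an ideal filtration with $\sigma(F)=\Lambda^n=-e(F)$. For any other ideal filtration, \eqref{e-QG} and the Teissier--Rees--Sharp inequality give
\[
\sigma(G)\ge\Lambda\cdot L^{n-1}\ge-e(F)^{1/n}e(G)^{1-1/n}.
\]
Thus $F$ is a minimizer, and Theorem \ref{t-main} applies.

(4) Choose $E_1$ with $A(E_1)<0$, so that $A(v_p)\to A(E_1)$. Take a finite map $X\to\bA^n$ sending $x$ to $0$, and let $w_p$ be the restriction of $v_p$. Then $A_{\bA^n}(w_p)$ is bounded, and $w_p(\fm_0)\to0$. By \cite{Li18}, the product $A_{\bA^n}(w)^{n-1}w(\fm_0)e(w)$ has a positive lower bound independent of $w$. Hence $e(v_p)\ge e(w_p)\to\infty$, and $\EH(v_p)\to-\infty$. There is no minimizer.
\end{proof}

\begin{cor}\label{c-fin}
Let $x\in(X,D)$ be any singularity which is log smooth away from $x$. Then $\Yam>-\infty$.
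\end{cor}
\begin{proof}
Let $r$ be sufficiently divisible and let $rD'\in|-r(K_X+D)|$ be general. Then $K_X+D+D'$ is $\bQ$-Cartier, and $(X,D+D')$ is lc away from $x$. By \eqref{e-ent}, $\sigma_{X,D}\ge\sigma_{X,D+D'}$ on ideal filtrations. Now apply Theorem \ref{t-QG}.
\end{proof}

\appendix
\section{Examples: singularities that are not $\bQ$-Gorenstein}

\begin{exmp}[Legendre]\label{x-pos}
Let $X$ be the cone over $(\mathbb P^1\times\mathbb P^1,\cO(p,q))$, with $p,q$ coprime and $p>5q$. By \cite{Leg11}, several nonproportional Reeb vectors on $X$ carry Sasaki metrics of constant scalar curvature. Each is a K-semistable degeneration of $X$ by \cite{CS18}. Since $X$ is toric it has a klt boundary, so $\Yam>0$ as in the proof of Corollary \ref{c-fin}. Thus the sign condition in the uniqueness statement of Theorem \ref{t-main} cannot be dropped.
\end{exmp}

\begin{exmp}\label{x-neg}
Let $C$ be a curve of genus $g\ge2$, let $\kappa=2g-2$, and let $\Sigma=\{a\le2b,\ b\le2a\}\subset\bR^2$. Put
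\[
X=\Spec\bigoplus_{(a,b)\in\Sigma\cap\bZ^2}R_{a,b},\qquad R_{a,b}=H^0(aK_C)\otimes H^0(bK_C).
\]
This fourfold is obtained by contracting the zero section of an affine toric bundle $Y\to C\times C$. Let $D$ be the image of the toric boundary $D_Y$. The pair $(X,D)$ is log smooth away from the vertex, so $\Yam>-\infty$. We show that $\Yam<0$ and that there is no K-semistable degeneration.

Let $G$ be a $(\bC^*)^2$-invariant filtration. Along a subsequence $\lambda\to\infty$, the fractions $\dim(R_{\lambda a,\lambda b}/G^\lambda)/\dim R_{\lambda a,\lambda b}$ converge weakly to a function $0\le h(a,b)\le1$. Then $e(G)=24\kappa^2\int_\Sigma ab\,h$.

The pair $(Y,D_Y)$ is lc, and $K_Y+D_Y$ is the pullback of $K_{C\times C}$. Hence
\[
\sigma(G)\ge-\kappa\,e(G;Z_1+Z_2),
\]
where $Z_1,Z_2$ are the images of very general fibers of the two maps $Y\to C$.

Suppose a subspace of $R_{a,b}$ restricts to an $r$-dimensional subspace of $H^0(bK_C)$ at a general point of the first factor. A general projection $H^0(bK_C)\to\bC^r$ embeds it in $H^0(aK_C)^{\oplus r}$. It follows that $e(G;Z_1)\le6\kappa\int_\Sigma b\,h$, and similarly for $Z_2$. Therefore
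\[
\sigma(G)+\tfrac14e(G)\ \ge\ 6\kappa^2\int_\Sigma(ab-a-b)\,h\ \ge\ 6\kappa^2\int_{\Sigma\cap\{ab<a+b\}}(ab-a-b).
\]
The first inequality is an equality for $G^\lambda=\bigoplus_{\psi(a,b)\ge\lambda}R_{a,b}$, where $\psi$ is positive, concave and rational piecewise linear, because the Rees divisors are then toric. Let $\psi$ tend to the concave function $ab/(a+b)$. We see that the last integral, which is negative, is the infimum over invariant filtrations. In particular $\Yam<0$.

Suppose $F$ is a K-semistable degeneration. By Theorem \ref{t-main} it is the unique minimizer, so it is invariant. Some rescaling of $F$ minimizes $\sigma+e/4$, and then $h$ is the indicator function of $\{ab<a+b\}$. So the limit distribution of the weights $(a,b,\lambda)$ of $\gr_FR$ is supported on the quadric cone $\lambda(a+b)=ab$.

By finite generation, as in the proof of Lemma \ref{l-int}, this distribution is a finite sum of linear images of Lebesgue measure on $\bR^4_{\ge0}$. The quadric contains no plane, so the distribution is supported on finitely many rays. This is impossible, since its projection to $\Sigma$ has density $\kappa^2ab$.
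\end{exmp}

\begin{thebibliography}{HMQWZ26}\small

\bibitem[BB17]{BB17} R. Berman and B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, {\it J. Amer. Math. Soc.} {\bf 30} (2017).

\bibitem[Bir12]{Bir12} C. Birkar, Existence of log canonical flips and a special LMMP, {\it Publ. Math. IH\'ES} {\bf 115} (2012).

\bibitem[Blu18]{Blu18} H. Blum, Existence of valuations with smallest normalized volume, {\it Compos. Math.} {\bf 154} (2018).

\bibitem[BLQ24]{BLQ24} H. Blum, Y. Liu and L. Qi, Convexity of multiplicities of filtrations on local rings, {\it Compos. Math.} {\bf 160} (2024).

\bibitem[BdFF12]{BdFF12} S. Boucksom, T. de Fernex and C. Favre, The volume of an isolated singularity, {\it Duke Math. J.} {\bf 161} (2012).

\bibitem[BJ18]{BJ18} S. Boucksom and M. Jonsson, A non-Archimedean approach to K-stability, arXiv:1805.11160.

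\bibitem[BHLT17]{BHLT17} C. Boyer, H. Huang, E. Legendre and C. T{\o}nnesen-Friedman, The Einstein--Hilbert functional and the Sasaki--Futaki invariant, {\it Int. Math. Res. Not.} (2017).

\bibitem[Che24]{Che24} Z. Chen, Stable degeneration of families of klt singularities with constant local volume, arXiv:2405.19273.

\bibitem[CS18]{CS18} T. Collins and G. Sz\'ekelyhidi, K-semistability for irregular Sasakian manifolds, {\it J. Differential Geom.} {\bf 109} (2018).

\bibitem[Cut14]{Cut14} S. D. Cutkosky, Asymptotic multiplicities of graded families of ideals and linear series, {\it Adv. Math.} {\bf 264} (2014).

\bibitem[HMQWZ26]{HMQWZ26} J. Han, M. Miao, L. Qi, L. Wang and T. Zhang, Stable degenerations of log Fano fibration germs, arXiv:2603.09269.

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, {\it Ann. Inst. Fourier} {\bf 62} (2012).

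\bibitem[JoM08]{JoM08} S.-Y. Jow and E. Miller, Multiplier ideals of sums via cellular resolutions, {\it Math. Res. Lett.} {\bf 15} (2008).

\bibitem[Kol13]{Kol13} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[LLS25]{LLS25} A. Lahdili, E. Legendre and C. Scarpa, The CR Yamabe invariant and constant scalar curvature Sasaki metrics, preprint, 2025.

\bibitem[Leg11]{Leg11} E. Legendre, Existence and non-uniqueness of constant scalar curvature toric Sasaki metrics, {\it Compos. Math.} {\bf 147} (2011).

\bibitem[Li18]{Li18} C. Li, Minimizing normalized volumes of valuations, {\it Math. Z.} {\bf 289} (2018).

\bibitem[Li21]{Li21} C. Li, K-stability and Fujita approximation, arXiv:2102.09457.

\bibitem[LX18]{LX18} C. Li and C. Xu, Stability of valuations: higher rational rank, {\it Peking Math. J.} {\bf 1} (2018); arXiv:1707.05561.

\bibitem[Liu18]{Liu18} Y. Liu, The volume of singular K\"ahler--Einstein Fano varieties, {\it Compos. Math.} {\bf 154} (2018).

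\bibitem[MSY08]{MSY08} D. Martelli, J. Sparks and S.-T. Yau, Sasaki--Einstein manifolds and volume minimisation, {\it Comm. Math. Phys.} {\bf 280} (2008).

\bibitem[Oda13]{Oda13} Y. Odaka, The GIT stability of polarized varieties via discrepancy, {\it Ann. of Math.} {\bf 177} (2013).

\bibitem[OX12]{OX12} Y. Odaka and C. Xu, Log-canonical models of singular pairs and its applications, {\it Math. Res. Lett.} {\bf 19} (2012).

\bibitem[Qi24]{Qi24} L. Qi, On the geometry of spaces of filtrations on local rings, preprint, 2024.

\bibitem[Xu20]{Xu20} C. Xu, A minimizing valuation is quasi-monomial, {\it Ann. of Math.} {\bf 191} (2020).

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, Uniqueness of the minimizer of the normalized volume function, {\it Camb. J. Math.} {\bf 9} (2021).

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, Stable degenerations of singularities, {\it J. Amer. Math. Soc.} {\bf 38} (2025).

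\bibitem[XZ26]{XZ26} C. Xu and Z. Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.

\end{thebibliography}
\end{document}
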